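\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Orb}{\operatorname{Orb}}
\newcommand{\del}{\operatorname{\partial Orb}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbP}{\mathbb P}
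\newcommand{\mbX}{\mathbb X}
\newcommand{\mbY}{\mathbb Y}
\newcommand{\mcC}{\mathcal C}
\newcommand{\mcE}{\mathcal E}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcJ}{\mathcal J}
\newcommand{\mcK}{\mathcal K}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcM}{\mathcal M}
\newcommand{\mcN}{\mathcal N}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcQ}{\mathcal Q}
\newcommand{\mcT}{\mathcal T}
\newcommand{\sfN}{\mathsf N}
\newcommand{\bOm}{\breve\Omega}

\begin{document}

\title{Arithmetic Transfer for cycles of Drinfeld type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the arithmetic transfer conjecture of Li and Mihatsch for the inner forms of $GL_{2n}$ of Hasse invariant $1/2n$ and $(n+1)/2n$, for every $n$ and over every $p$-adic field. We also formulate and prove its analog for ramified quadratic extensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
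\tableofcontents

\section{Introduction}

\subsection{Background}

A unitary Shimura variety of dimension $2n-1$ contains cycles of dimension $n-1$ that are cut out by multiplication by a quadratic field. Their heights are expected to compute central derivatives of $L$-functions. The relative trace formulas of Guo \cite{Guo} and Leslie--Xiao--Zhang \cite{LXZ} offer an approach to this relation, see \cite[\S1.1]{LM}. At a place where the unitary group becomes an inner form of $GL_{2n}$, the approach requires an identity between intersection numbers on Rapoport--Zink spaces and derivatives of orbital integrals. Li and Mihatsch \cite{LM} formulated this identity for all inner forms, as an arithmetic transfer (AT) conjecture.

For the split form, their conjecture follows from the linear arithmetic fundamental lemma, which was verified for $n\le 2$ in \cite{Li, Li4, LMnb}. Hultberg and Mihatsch \cite{HM} reduced the case of Hasse invariant $1/2$ to that lemma. The closest earlier result is the main theorem of \cite{LM}. It treats the division algebras of degree $4$, of invariant $1/4$ and $3/4$, for an unramified quadratic extension. Its proof determines both sides completely, and for invariant $3/4$ this includes all embedded components of the intersection.

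These two algebras are the case $n=2$ of two infinite families, those for which the cycle is a Drinfeld half space. In this paper we prove AT for both families and for all quadratic extensions.

\subsection{The Arithmetic Transfer Conjecture}

Let $E/F$ be a quadratic extension of $p$-adic fields, with residue cardinalities $q_E$ and $q$. Let $D\supset E$ be a central simple $F$-algebra of degree $2n$ and Hasse invariant $\lambda$, and let $C$ be the centralizer of $E$. Fix maximal orders $O_C\subset O_D$ and put $f_D=1_{O_D^\times}$.

To an isogeny class $b$ of special $O_C$-modules one attaches regular formal schemes $\mcM_C\subset\mcM_D$ of dimensions $n$ and $2n$. They carry actions of groups $H_b\subset G_b$. For regular semi-simple $g\in G_b$, let $\Int(g)$ be the intersection number of $\mcM_C$ and $g\mcM_C$, taken modulo a lattice in their common stabilizer. On $G'=GL_{2n}(F)$, let $\Orb(\gamma,f',s)$ be the Guo--Jacquet orbital integral and let $\del(\gamma,f')$ be its derivative at $s=0$. All definitions are given in \S\ref{s:inv} and \S\ref{s:moduli}.

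\begin{conj}[{\cite[Conjecture 4.24]{LM}}]\label{conj:AT}
Assume that $E/F$ is unramified. Then $f_D$ has a transfer $f'\in C_c^\infty(G')$ such that, for all regular semi-simple $\gamma\in G'$,
\begin{equation}\label{eq:AT}
\del(\gamma,f')=\begin{cases}\Int(g)\log(q_E)&\text{if $\gamma$ matches $g\in G_b$ for some $b$,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}
\end{conj}

By \cite[\S4.5]{LM}, this is equivalent to the statement that \emph{every} transfer of $f_D$ satisfies \eqref{eq:AT} up to a correction term $\Orb(\gamma,f'_{\mathrm{corr}})$.

\subsection{Invariant $1/2n$ and $(n+1)/2n$}

The algebra $C$ has invariant $2\lambda$ over $E$. We assume from now on that this equals $1/n$, that is,
\begin{equation}\label{eq:lambda}
\lambda\in\Big\{\frac1{2n},\ \frac{n+1}{2n}\Big\}.
\end{equation}
Then $b$ is unique and $\mcM_C$ is Drinfeld's space for $E$. The ambient space $\mcM_D$ is a Drinfeld space only for the first value of $\lambda$. For the second, no explicit description of it is available in general.

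\begin{thm}\label{thm:A}
Let $n\geq1$, let $E/F$ be any quadratic extension of $p$-adic fields, and assume \eqref{eq:lambda}. Then $f_D$ has a transfer $f'$ that satisfies \eqref{eq:AT}. In particular, Conjecture \ref{conj:AT} holds for $D$.
\end{thm}

There is no restriction on $p$, so wild ramification is allowed. The ramified case is not considered in \cite{LM}, and its formulation needs one adjustment. In that case $\mcM_C$ is stable under the normalizer of $H_b$, and we let the orbital integrals depend on $s$ in a way that has the same symmetry, see \eqref{eq:tau}. Their values at $s=0$ are the usual ones.

Theorem \ref{thm:A} rests on a formula for $\Int(g)$ modulo orbital integrals. Let $\delta\in F[T]$ be the invariant polynomial of $g$, and put $L=F[T]/(\delta)$ and $r=v(\delta(0))$. Let $e$ be the ramification index of $E/F$ and let $f(L/F)$ denote the inertia degree. Define
\begin{equation}\label{eq:m}
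\nu(\delta)=\begin{cases}e\cdot f(L/F)&\text{if $L$ is a field,}\\0&\text{otherwise,}\end{cases}
\qquad
m(\delta)=\nu(\delta)\cdot\begin{cases}\max\{r,0\}&\text{if $e=1$,}\\ |r|&\text{if $e=2$.}\end{cases}
\end{equation}

\begin{thm}\label{thm:B}
Under the same assumptions, there exists $f_b\in C_c^\infty(G_b)$ such that, for all regular semi-simple $g\in G_b$,
$$\Int(g)=\tfrac e2\,m(\delta)+\Orb(g,f_b).$$
\end{thm}

\subsection{Key Aspects}

As in \cite{Mi, RSZ}, we match the logarithmic singularities of the two sides and absorb the rest into the test function. We never determine the scheme $\mcM_C\cap g\mcM_C$. The proof of Theorem \ref{thm:B} has three steps.

\smallskip
(1) We distribute Euler characteristics over the strata of $\mcM_C$. This writes $\Int(g)$ as the orbital integral of a function on $G_b/H_b$ that is locally constant except at one or two points. Local constancy of intersection numbers in families was studied by Mihatsch \cite{Mi2}. Near the exceptional points, the period morphism identifies the intersection with the zero locus of a \emph{linear} section of the normal bundle.

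\smallskip
(2) Modulo orbital integrals, the Euler characteristic of this section does not depend on the integral structure of the normal bundle (Proposition \ref{prop:indep}). So nothing needs to be known about the special fiber of $\mcM_D$. This also explains the observation in \cite{LM} that the answers for $1/4$ and $3/4$ differ by an orbital integral.

\smallskip
(3) For one convenient integral structure, we compute the Euler characteristic exactly (Proposition \ref{prop:standard}). It is an integral against a discrete Chern measure, similar to the measures of Chambert-Loir \cite{CL}. We show that this measure is concentrated over a fixed point set in the building, and we find its total mass on a compactification. For $n=2$, this corresponds to the cancellations on the tree in \cite{KR} and \cite[\S12]{LM}.

\smallskip
On the analytic side, the term $m(\delta)$ comes from the Euler--Poincar\'e function of Kottwitz \cite{Ko}. The remaining terms are handled by the smooth transfer of C.~Zhang and Xue \cite{CZ, Xue}.

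\subsection{Open Directions}

We do not prove Conjecture \ref{conj:AT} for the other Hasse invariants. There, $\mcM_C$ is not a $p$-adic formal scheme and several isogeny classes contribute, so step (1) does not apply.

The function $f_b$ is built from Euler characteristics of explicit sheaves, but we do not evaluate it in closed form. For $n=2$ and unramified $E$, the result of \cite{LM} is more precise in this respect. We also make no claim on whether the parahoric function proposed in \cite[Conjecture 1.1]{LM} is a transfer of $f_D$.

\subsection{Layout of the paper}

Part 1 introduces the orbital integrals and the intersection numbers for arbitrary $E/F$. Part 2 constructs a transfer of $f_D$ with known derivative. In Part 3 we deduce Theorem \ref{thm:A} from Theorem \ref{thm:B} and then carry out the three steps above.

\part{The Setting}

\section{Invariants and Transfer}\label{s:inv}

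\subsection{Invariants}

Let $\pi$, $v$ and $|\cdot|$ be a uniformizer, the normalized valuation and the normalized absolute value of $F$. Put $v_E=e\cdot v$. Let $\sigma:a\mapsto\bar a$ be the conjugation of $E/F$ and let $\eta$ be the associated character of $F^\times$. Hasse invariants are normalized as in \cite[\S3.1]{LM}. All Haar measures give volume $1$ to maximal compact subgroups.

We recall some facts from \cite[\S2]{LM}, where $E$ is arbitrary. Let $A\supset E$ be central simple of degree $2n$ over $F$. Write $A=A_+\oplus A_-$ and $g=g_++g_-$ for the decomposition into $E$-linear and conjugate linear parts, and put $H_A=A_+^\times$. If $g$ and $g_+$ are invertible, then $gH_A=(1+z)H_A$ with $z=g_-g_+^{-1}\in A_-$. The reduced characteristic polynomial of $z^2$ is the square of a monic polynomial $\delta$, the \emph{invariant} of $g$. We call $g$ and $z$ regular semi-simple if $\delta$ is separable and $\delta(0)\neq0$.

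In this case, $\delta$ determines the double coset of $g$. The $H_A$-orbits of $gH_A$ and of $z$ are closed, and their stabilizer is $L^\times$, where $L=F[z^2]\cong F[T]/(\delta)$. The algebra generated by $E$ and $z$ is the quaternion algebra $(E\otimes_FL)\oplus(E\otimes_FL)z$ over $L$. For $f\in C_c^\infty(A^\times)$, we put
\begin{equation}\label{eq:orbA}
\Orb(g,f)=\int_{L^\times\backslash H_A}\bar f(h^{-1}g)\,dh,\qquad \bar f(g)=\int_{H_A}f(gh)\,dh.
\end{equation}
Every element of $C_c^\infty(A^\times/H_A)$ has the form $\bar f$. We write $G=D^\times$ and $H=C^\times$. (Passing to the opposite groups, as in \cite[\S4]{LM}, does not change orbital integrals.)

Let $\delta$ be monic and irreducible of degree $n$, with $\delta(0)\delta(1)\neq0$. The above quaternion algebra splits if and only if $\eta(N_{L/F}(z^2))=1$. So \cite[Corollary 2.8]{LM} gives
\begin{equation}\label{eq:occurs}
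\delta\text{ occurs in }A^\times\iff \eta\big((-1)^n\delta(0)\big)=(-1)^{2n\cdot\mathrm{inv}(A)}.
\end{equation}
We define $\varepsilon(\delta)=(-1)^{2n\lambda}\eta((-1)^n\delta(0))$. Since $C$ is a division algebra, the invariants that occur in $G$ are precisely the irreducible $\delta$ with $\varepsilon(\delta)=1$.

\subsection{Orbital Integrals on $G'$}

Let $H'=GL_n(F)\times GL_n(F)\subset G'$ and write $\gamma=(\gamma_{ij})$ as a $2\times2$ block matrix. It is regular semi-simple if all blocks are invertible and if the characteristic polynomial $\delta$ of
$$w(\gamma)=\gamma_{11}^{-1}\gamma_{12}\gamma_{22}^{-1}\gamma_{21}$$
is separable. Elements with the same invariant $\delta$ are said to match. Put
\begin{equation}\label{eq:tau}
\Omega(\gamma,s)=\eta\big(\det(\gamma_{21}\gamma_{22}^{-1})\big)\,|\tau(\gamma)|^s,\qquad
\tau(\gamma)=\begin{cases}\det(\gamma_{12}^{-1}\gamma_{21})&\text{if $e=1$,}\\ \det(\gamma_{11}^{-1}\gamma_{12}^{-1}\gamma_{21}\gamma_{22})&\text{if $e=2$,}\end{cases}
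\end{equation}
and
$$\Orb(\gamma,f',s)=\int_{(H'\times H')_\gamma\backslash (H'\times H')}f'(h_1^{-1}\gamma h_2)\,\Omega(h_1^{-1}\gamma h_2,s)\,dh_1dh_2 .$$
For $e=1$ this is the definition of \cite[\S3.2]{LM}. For $e=2$, the factor $\Omega$ is invariant under right multiplication by $j'=\left(\begin{smallmatrix}&1\\1&\end{smallmatrix}\right)$, which inverts the roots of $\delta$. We write $\Orb(\gamma,f')$ for the value at $s=0$.

A function $f'$ is a \emph{transfer} of $f\in C_c^\infty(A^\times)$ if $\Orb(\gamma,f')=\Orb(g,f)$ whenever $\gamma$ matches $g$, and $\Orb(\gamma,f')=0$ whenever $\gamma$ has no match in $A^\times$.

\begin{thm}[{\cite[Theorem 1.2]{CZ}, \cite[Proposition 2.9]{Xue}}]\label{thm:transfer}
Every $f\in C_c^\infty(A^\times)$ has a transfer. Assume that $A=M_n(B)$ for a quaternion algebra $B$. Then, conversely, every $f'$ whose orbital integrals vanish at all $\gamma$ without a match in $A^\times$ is a transfer of some $f$.
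\end{thm}

The references normalize the transfer factor differently. Up to twisting $f'$ by $\eta\circ\det$, the normalizations differ by a product of some of the signs $\eta(-1)^n$, $\eta(\delta(0))$ and $\eta(\delta(1))$. On $A^\times$, the first two are constant and the third equals $\eta(\Nrd(g))$. So the statement is not affected.

\section{Moduli Spaces}\label{s:moduli}

\subsection{The Cycle}

Let $\breve F$ be the completion of a maximal unramified extension of $F$ and put $\breve E=E\breve F$. A \emph{special $O_D$-module} over a $\Spf O_{\breve F}$-scheme is a strict $O_F$-module $X$ of height $4n^2$ with an $O_D$-action such that every $x\in O_D$ acts on $\Lie(X)$ with its reduced characteristic polynomial. In the same way, a \emph{special $O_C$-module} over a $\Spf O_{\breve E}$-scheme is a strict $O_E$-module of $O_E$-height $n^2$ with an $O_C$-action that satisfies this condition for $C/E$.

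Over the residue field, special $O_C$-modules form one isogeny class \cite[Lemma 3.60]{RZ}. Fix one such module $\mbY$ and put $\mbX=O_D\otimes_{O_C}\mbY$. Let $\mcM=\mcM_C$ and $\mcM_D$ be the moduli spaces of special modules with a quasi-isogeny $\rho$ from $\mbY$, resp. $\mbX$. Put
$$C_b=\End^0_C(\mbY),\quad D_b=\End^0_D(\mbX),\quad H_b=C_b^\times,\quad G_b=D_b^\times.$$
The groups act from the left, by $\rho\mapsto\rho g^{-1}$. We use the following results.

\smallskip
(a) The formal scheme $\mcM_D$ is regular of dimension $2n$ \cite[Proposition 4.13]{LM}.

\smallskip
(b) We have $C_b=\End_E(W)$ with $W=E^n$. There is an $H_b$-equivariant isomorphism $\mcM\cong\mbZ\times\bOm$, where $\bOm$ is Deligne's formal scheme for $W$ over $O_{\breve E}$ and where $H_b$ acts on $\mbZ$ through $v_E\circ\det$ (Drinfeld \cite{Dr}, see \cite[Theorem 3.72]{RZ}). In particular, $\mcM$ is $p$-adic and semi-stable of dimension $n$, and the components of its special fiber are proper. The points of $\bOm^\an$ with values in a field $K$ are the \emph{injective} $E$-linear maps $\varphi:W\to K$, up to scalars.

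\smallskip
The algebra $D_b$ has invariant $1/2n-\lambda\in\{0,1/2\}$ \cite[\S4.1]{LM}. By \eqref{eq:occurs}, an irreducible $\delta$ occurs in $G_b$ if and only if $\varepsilon(\delta)=-1$. We write
$$D_b=M_n(E)\oplus M_n(E)j,\qquad ja=\bar aj,\qquad j^2=u\in F^\times.$$
After scaling $j$, we may assume that $v(u)\geq0$, and that $v(u)=0$ if $e=2$. Put $N_b=H_b$ if $e=1$ and $N_b=H_b\sqcup H_bj$ if $e=2$.

\begin{prop}\label{prop:cycle}
(1) The functor $Y\mapsto O_D\otimes_{O_C}Y$ defines a closed immersion $\mcM\to\mcM_D$ over $O_{\breve F}$.

\noindent(2) Assume that $e=2$. Then $O_D^\times\cap D_-\neq\emptyset$, and $\mcM\subset\mcM_D$ is stable under $N_b$.
\end{prop}

\begin{proof}
(1) For $e=1$, this is \cite[Proposition 4.15]{LM}. The following argument works for both values of $e$. The right $O_C$-module $O_D$ is free of rank $2$. Since $\mcM$ is flat, the condition on $\Lie(O_D\otimes_{O_C}Y)$ can be checked on the generic fiber. There it holds for every representation of $D$ of dimension $2n$.

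The ring $\End_{O_C}(O_D)\cong M_2(O_C)$ acts on $\mbX$. The locus in $\mcM_D$ to which this action lifts is closed \cite[Proposition 2.9]{RZ}. Over it, Morita equivalence gives $X=O_D\otimes_{O_C}Y$ for a unique framed $O_C$-module $Y$. Then $\mcM$ is cut out by two further closed conditions. The first is that $O_E$ acts on $\Lie(Y)$ by scalars, namely through $E\subset\breve F$ if $e=1$. If $e=2$, these scalars define the $O_{\breve E}$-structure on the base. The second is that $Y$ is special.

(2) We have $v(\Nrd_{D/F}(C^\times))=v(N_{E/F}(E^\times))=\mbZ$. So there is $\iota\in D_-$ whose reduced norm is a unit. If $D$ is a division algebra, then $\iota\in O_D^\times$. Otherwise $D$ has index $n$, and its simple module has dimension one over $C$. The order $O_D$ is the stabilizer of a lattice $\Lambda$ in this module. Since $\iota$ normalizes $O_C$, both $\Lambda$ and $\iota\Lambda$ are $O_C$-lattices, so one contains the other. They have the same volume, so again $\iota\in O_D^\times$.

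Let $Y^\iota$ be $Y$ with $x\in O_C$ acting as $\iota x\iota^{-1}$. It is special for the conjugate $O_{\breve E}$-structure on the base, and $d\otimes y\mapsto d\iota^{-1}\otimes y$ is an isomorphism $O_D\otimes Y^\iota\cong O_D\otimes Y$. Choose a $C$-linear quasi-isogeny $\beta:\mbY\to\mbY^\iota$. It induces a conjugate linear element of $G_b$. Composing the framing with this element restricts to the automorphism $(Y,\rho)\mapsto(Y^\iota,\rho\beta)$ of $\mcM$.
\end{proof}

\subsection{Periods}\label{ss:periods}

Let $V$ be the $2n$-dimensional $\breve F$-vector space that corresponds to the isocrystal of $\mbX$ under Morita equivalence for $D\otimes_F\breve F$. The period morphism $\mcM_D^\an\to\mbP(V)$ sends a point to the line quotient $\varphi:V\to\mcL$ given by its Lie algebra. It is \'etale and $G_b$-equivariant \cite[Proposition 5.17]{RZ}. Thus, if $x$ has period $\varphi$, then $g^{-1}x$ has period $\varphi\circ g$.

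Decompose $V\otimes_{\breve F}\breve E=V_+\oplus V_-$ under the action of $E\subset D_b$, and identify $V_+$ with $W\otimes_E\breve E$ as a $C_b$-module. Over $\mcM$, the period vanishes on $V_-$. On each connected component, the resulting map is the inclusion $\bOm^\an\subset\mbP(V_+)$, see \cite[Chapter 5]{RZ}. (Equivariance forces this, because the image of a point is fixed by the stabilizer of that point in the Lie algebra of $SL(W)$.)

For $z=aj\in D_{b,-}$, let $y=y(z)$ be the conjugate linear endomorphism $w\mapsto a\bar w$ of $W$. The map $z\mapsto y$ is $H_b$-equivariant, and $z^2=uy^2$. We identify $W\otimes_{E,\sigma}\breve E$ with $V_-$ through $w\mapsto j^{-1}\bar w$. Then $z:V_-\to V_+$ is given by $y$. Since the period morphism is \'etale, the normal bundle of $\mcM^\an\subset\mcM_D^\an$ is the bundle of conjugate linear maps
\begin{equation}\label{eq:N}
\sfN=\Hom_\sigma(W,\mcL).
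\end{equation}
Every $z$ defines the section $s_z=\varphi\circ y$ of $\sfN$. If $z\neq0$, then $s_z$ has no zeros, because $\varphi$ is injective on $W$.

\subsection{Intersection Numbers}

By a \emph{torsion sheaf} we mean a coherent $\mcO_\mcM$-module that is locally killed by a power of $p$. For $g\in G_b$, we regard
$$\mcT(g)=\mcO_\mcM\otimes^{\mathbb L}_{\mcO_{\mcM_D}}\mcO_{g\mcM}$$
as a complex on $\mcM$. It is the derived pull back of $\mcO_\mcM$ along $g^{-1}:\mcM\to\mcM_D$. It only depends on $gN_b$, and $h^*\mcT(g)=\mcT(h^{-1}g)$ for $h\in H_b$.

\begin{lem}\label{lem:basic}
Let $U\subset\mcM$ be open and quasi-compact.

\noindent(1) For every $k$, the reduction modulo $p^k$ of $g^{-1}:U\to\mcM_D$ is locally constant in $g$.

\noindent(2) The set of $g$ with $U\cap g\mcM\neq\emptyset$ is relatively compact in $G_b/H_b$.

\noindent(3) If $g\notin N_b$, then the ideal of $U\cap g\mcM$ in $\mcO_U$ contains a power of $p$.
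\end{lem}

\begin{proof}
The reduction of $U$ modulo $p^k$ is a noetherian scheme. So over it, $\rho$ and $\rho^{-1}$ have bounded denominators. Hence all elements of $G_b$ close to $1$ lift to automorphisms of the universal object, which proves (1). For the same reason, the set of $g$ with $U\cap gU\neq\emptyset$ is relatively compact in $G_b$. We may enlarge $U$ so that $H_bU=\mcM$, and (2) follows.

If (3) fails, then $\mcM^\an$ and $g\mcM^\an$ have a common point, with period $\varphi$ say. Then $\varphi\circ g$ vanishes on $V_-$, or $e=2$ and it vanishes on $V_+$. The second case is the one where the two $\breve E$-structures on the point are conjugate. As $\varphi$ is injective on $W$, we obtain $g_-=0$ in the first case and $g_+=0$ in the second. So $g\in N_b$.
\end{proof}

Let $g$ be regular semi-simple and write $L^\times=\Gamma\times O_L^\times$. Let $\mcF$ be an $L^\times$-equivariant torsion sheaf whose support is quasi-compact modulo $\Gamma$. Choose $\Gamma'\subseteq\Gamma$ of finite index that acts discontinuously for the Zariski topology, and put
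$$\chi_\Gamma(\mcF)=[\Gamma:\Gamma']^{-1}\chi(\Gamma'\backslash\mcM,\mcF).$$
Here, $\chi$ is the alternating sum of the lengths of the cohomology groups. For a complex, $\chi_\Gamma$ denotes the alternating sum over its homology sheaves. These conventions apply to $\mcT(g)$, by Lemma \ref{lem:basic} and because the orbit of $gH_b$ is closed.

\begin{defn}
We put $\Int(g)=\chi_\Gamma(\mcT(g))$. For $e=1$, this is \cite[Definition 4.21]{LM}.
\end{defn}

\part{Orbital integrals for $GL_{2n}$}

\section{Construction of Test Functions}\label{s:test}

The main result of this part is the following.

\begin{prop}\label{prop:analytic}
The function $f_D$ has a transfer $f'$ such that
$$\del(\gamma,f')=\begin{cases}m(\delta)\log(q)&\text{if $\varepsilon(\delta)=-1$,}\\0&\text{otherwise.}\end{cases}$$
\end{prop}

We begin with two lemmas. The first is taken from \cite[\S4.5]{LM}.

\begin{lem}\label{lem:theta}
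For every $f'\in C_c^\infty(G')$, there is $\theta(f')\in C_c^\infty(G')$ with $\Orb(\gamma,\theta(f'))=0$ and $\del(\gamma,\theta(f'))=\Orb(\gamma,f')$ for all $\gamma$.
\end{lem}

\begin{proof}
Let $h=\mathrm{diag}(\pi,1,\ldots,1)$. Then $\Omega(h\gamma,s)=q^{es}\Omega(\gamma,s)$. So we may take $\theta(f')(\gamma)=(f'(h^{-1}\gamma)-f'(\gamma))/(e\log q)$.
\end{proof}

\begin{lem}\label{lem:EP}
Let $\psi:\mbZ\to\mathbb C$ vanish for $r\leq0$ and be constant for $r\gg0$. Then there are $f'_{\psi,\pm}\in C_c^\infty(G')$ such that
$$\Orb(\gamma,f'_{\psi,\pm},s)=\tfrac12\,\nu(\delta)\,\psi(r)\,\big(q^{rs}\pm\varepsilon(\delta)q^{-rs}\big).$$
\end{lem}

\begin{proof}
For $w\in M_n(O_F)$, let $a_k(w)$ be the number of $w$-stable chains of $k$ proper non-zero subspaces of $(O_F/\pi)^n$. Define $\phi\in C_c^\infty(M_n(F))$ by
$$\phi(w)=e\,n\,\psi(v(\det w))\sum_{k\geq0}\frac{(-1)^k}{k+1}\,a_k(w)$$
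if $w\in M_n(O_F)$ is topologically nilpotent, and by $\phi(w)=0$ otherwise. We claim that for $w$ with characteristic polynomial $\delta$,
\begin{equation}\label{eq:EP}
\int_{L^\times\backslash GL_n(F)}\phi(h^{-1}wh)\,dh=\nu(\delta)\psi(r).
\end{equation}
This is Kottwitz's argument \cite{Ko}. Both sides vanish unless $w$ is topologically nilpotent, so assume that it is. The integral is a sum over the $w$-stable lattices in $F^n$ modulo $\Gamma$. Let $\Gamma_0$ be the kernel and $d\mbZ$ the image of $v\circ\det$ on $\Gamma$. The sum over the lattices of a given volume, modulo $\Gamma_0$, is periodic in the logarithmic volume with period $d$, and $d$ divides $n$. So the integral is $d/n$ times the sum over homothety classes modulo $\Gamma_0$. It therefore equals $e\,d\,\psi(r)\chi(\Gamma_0\backslash\mathcal B^w)$, where $\mathcal B^w$ is the fixed complex of $1+w$ in the building of $PGL_n(F)$. This complex is contractible, and the free abelian group $\Gamma_0$ acts freely on it. So the Euler characteristic is $1$ if $L$ is a field, in which case $d=f(L/F)$, and it is $0$ otherwise. This proves \eqref{eq:EP}.

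Let $\mathbf 1$ be the indicator function of $GL_n(O_F)$ and put
\begin{align*}
f'_1(\gamma)&=\mathbf 1(\gamma_{11})\mathbf 1(\gamma_{21})\mathbf 1(\gamma_{22})\,\eta\big(\det(\gamma_{21}\gamma_{22}^{-1})\big)\,\phi(w(\gamma)),\\
f'_2(\gamma)&=\mathbf 1(\gamma_{11})\mathbf 1(\gamma_{12})\mathbf 1(\gamma_{22})\,\eta\big(\det(\gamma_{11}^{-1}\gamma_{12})\big)\,\phi(w(\gamma)).
\end{align*}
Both are locally constant and supported in $GL_{2n}(O_F)$. The integration over three of the four factors $GL_n(F)$ of $H'\times H'$ contributes $1$, and the fourth gives \eqref{eq:EP}. So the two orbital integrals are $\nu(\delta)\psi(r)q^{rs}$ and $\nu(\delta)\psi(r)\eta((-1)^n\delta(0))q^{-rs}$. Take $f'_{\psi,\pm}=(f'_1\pm(-1)^{2n\lambda}f'_2)/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:analytic}]
Let $\psi$ be the indicator function of $\mbZ_{>0}$. Let $B\subset G/H$ be the set of all $(1+z)H$ with $z\in D_-$ topologically nilpotent. It is compact and open because $C$ is a division algebra. Its indicator function has orbital integral $\vol(L^\times\backslash C^\times)\psi(r)=\nu(\delta)\psi(r)$.

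If $e=1$, choose $f_0$ with $\bar f_0=1_B$ and put $f'_0=f'_{\psi,+}$. If $e=2$, take $\iota\in O_D^\times\cap D_-$, choose $f_0$ with $\bar f_0=1_B+1_{B\iota}$, and put $f'_0(\gamma)=f'_{\psi,+}(\gamma)+f'_{\psi,+}(\gamma j')$. Right multiplication by $\iota$ or $j'$ replaces $r$ by $-r$ and preserves $\nu$ and $\varepsilon$. So in both cases, Lemma \ref{lem:EP} shows that $f'_0$ is a transfer of $f_0$ and has the derivative stated in the proposition. It remains to find a transfer of $f_D-f_0$ with derivative $0$.

Consider the continuous bi-invariant functions $t_\pm(g)=|\Nrd(g_\pm)/\Nrd(g)|$ on $G$, and their analogs on $G'$. On regular semi-simple elements of either group, $t_+=|\delta(1)|^{-1}$ and $t_-=|\delta(0)/\delta(1)|$. Every non-zero element of $D_\pm$ is invertible. So on $G/H$, each of $t_\pm$ vanishes at exactly one point. The function $\bar f_D-\bar f_0$ vanishes at the zero $H$ of $t_-$. If $e=2$, it also vanishes at the zero $\iota H$ of $t_+$. Thus there is $t_0>0$ such that on its support $t_-\geq t_0$, and also $t_+\geq t_0$ if $e=2$.

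Take any transfer of $f_D-f_0$ and multiply it by the indicator function of the open and closed subset of $G'$ defined by the same inequalities. The result $f'_3$ is again a transfer. On its support, $\log|\tau|$ is finite and locally constant, so $\del(\gamma,f'_3)=\Orb(\gamma,f'_3\log|\tau|)$. Hence $f'=f'_0+f'_3-\theta(f'_3\log|\tau|)$ has the required properties.
\end{proof}

\part{Intersection numbers on $\mcM_{1/2n}$ and $\mcM_{(n+1)/2n}$}

\section{Main Results}\label{s:main}

We first show that the two theorems of the introduction reduce to the geometric one.

\begin{proof}[Proof of Theorem \ref{thm:A}, assuming Theorem \ref{thm:B}]
Let $f'$ be as in Proposition \ref{prop:analytic} and let $f'_b$ be a transfer of $f_b$. If $m(\delta)\neq0$, then $\delta$ is irreducible, so it occurs in $G_b$ exactly when $\varepsilon(\delta)=-1$. Moreover, $\frac e2\log(q_E)=\log(q)$. Hence $f'+\log(q_E)\,\theta(f'_b)$ is a transfer of $f_D$ that satisfies \eqref{eq:AT}.
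\end{proof}

We next introduce the linear models of the intersection problem.

\begin{defn}\label{def:K}
A \emph{lattice} in $\sfN$ is an $H_b$-equivariant vector bundle $\mcN$ on $\mcM$ with an equivariant identification of its generic fiber with $\sfN$. Let $d_z$ denote contraction with $s_z$. For $z\in D_{b,-}$, define a complex $\mcK(\mcN,z)$ with differential $d_z$ and an ideal $\mcJ(\mcN,z)$ by
$$\mcK_i(\mcN,z)=\textstyle\bigwedge^i\mcN^\vee+d_z\big(\bigwedge^{i+1}\mcN^\vee\big)\subset\bigwedge^i\mcN^\vee[1/p],\qquad \mcJ(\mcN,z)=\mcO_\mcM\cap d_z(\mcN^\vee).$$
For regular semi-simple $z$, put $I(\mcN,z)=\chi_\Gamma(\mcK(\mcN,z))$.
\end{defn}

Wherever $s_z$ is a section of $\mcN$, the complex $\mcK(\mcN,z)$ is its Koszul complex. Lemma \ref{lem:K} will show that $I(\mcN,z)$ is defined. One example of a lattice is the normal bundle $\mcN_D$ of $\mcM\subset\mcM_D$.

Let $\mathfrak n\subset D_{b,-}$ be the open and closed set of topologically nilpotent elements. The map $z\mapsto(1+z)H_b$ embeds $\mathfrak n$ as an open subset of $G_b/H_b$. The following three propositions are proved in \S\ref{s:linear} and \S\ref{s:standard}.

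\begin{prop}\label{prop:linear}
There is $f\in C_c^\infty(G_b)$ such that, for all regular semi-simple $g=1+z$,
$$\Int(g)=\Orb(g,f)+1_{\mathfrak n}(z)\,I(\mcN_D,z)+(e-1)\,1_{\mathfrak n}(z^{-1})\,I(\mcN_D,z^{-1}).$$
\end{prop}

\begin{prop}\label{prop:indep}
For any two lattices $\mcN$ and $\mcN'$, there is $\phi\in C_c^\infty(D_{b,-})$ such that, for all regular semi-simple $z$,
$$I(\mcN',z)-I(\mcN,z)=\int_{L^\times\backslash H_b}\phi(h^{-1}zh)\,dh.$$
\end{prop}

\begin{prop}\label{prop:standard}
There is a lattice $\mcN_0$ such that, for all regular semi-simple $z$,
$$I(\mcN_0,z)=\tfrac e2\,\nu(\delta)\max\{r-nv(u),0\}.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\phi$ be given by Proposition \ref{prop:indep} for $\mcN_0$ and $\mcN_D$. Then $1_{\mathfrak n}\phi$ extends by zero to an element of $C_c^\infty(G_b/H_b)$. Right multiplication by $j$ sends $(1+z)H_b$ to $(1+z^{-1})H_b$. So after changing $f$, Proposition \ref{prop:linear} holds with $\mcN_0$ in place of $\mcN_D$.

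If $I(\mcN_0,z)\neq0$, then $\delta$ is irreducible and $r>0$, so $z\in\mathfrak n$. Thus the factors $1_{\mathfrak n}$ can be dropped. This finishes the proof if $e=2$, where $v(u)=0$. If $e=1$, then $m(\delta)/2-I(\mcN_0,z)=\nu(\delta)\psi(r)$ with $\psi(r)=\frac12\min\{\max\{r,0\},nv(u)\}$. This is an orbital integral on $G_b$, by the second part of Theorem \ref{thm:transfer} applied to $f'_{\psi,-}$.
\end{proof}

\begin{ex}
Let $n=2$ and $e=1$. For $r>0$, the term $m(\delta)/2$ equals $r$, $r/2$ or $0$ according as $L$ is inert, ramified or split. This is the value of $\Int(g)$ for $\lambda=1/4$ found in \cite[\S12]{LM}. For $\lambda=3/4$, the term $\Orb(g,f_b)$ is the additional lattice count in \cite[\S13]{LM}, which does not vanish identically.
\end{ex}

\section{Local Euler Characteristics}\label{s:local}

For a torsion sheaf $\mcF$, put $\gr\mcF=\bigoplus_kp^k\mcF/p^{k+1}\mcF$.

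\begin{lem}\label{lem:ell}
There are a quasi-compact open $U\subset\mcM$ and a rational valued function $\ell$ on torsion sheaves with the following properties. The number $\ell(\mcF)$ only depends on the isomorphism class of $\gr\mcF|_U$, and $\ell(0)=0$. Whenever $\chi_\Gamma(\mcF)$ is defined,
\begin{equation}\label{eq:ell}
\chi_\Gamma(\mcF)=\int_{L^\times\backslash H_b}\ell(h^*\mcF)\,dh.
\end{equation}
\end{lem}

\begin{proof}
Stratify the special fiber of $\mcM$ according to the set of components that pass through a point. Let $M_k$ be the union of the strata of dimension $\leq k$. We define integers $\chi_S(\mcF)$ for all strata $S$ and all $\mcF$ supported on $M_k$, by induction on $k$. Put $\chi_S(\mcF)=0$ if $\dim S>k$.

For a stratum $S$ of dimension $k$, let $\mcF_S$ be the quotient of $\mcF$ by its largest subsheaf supported on $M_k\setminus S$. It is supported on the proper variety $\overline S$, and we put $\chi_S(\mcF)=\chi(\mcF_S)$. The kernel and cokernel of $\alpha:\mcF\to\bigoplus_{\dim S=k}\mcF_S$ are supported on $M_{k-1}$. For $\dim S<k$, we put $\chi_S(\mcF)=\chi_S(\ker\alpha)-\chi_S(\operatorname{coker}\alpha)$.

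All sheaves in this recursion are obtained from $\mcF$ by local operations. So $\chi_S(\mcF)$ only depends on $\mcF$ near $\overline S$, and $\chi_{hS}(\mcF)=\chi_S(h^*\mcF)$. By the additivity of Euler characteristics,
$$\chi_\Gamma(\mcF)=\chi_\Gamma(\gr\mcF)=\sum_{S\text{ mod }\Gamma}\chi_S(\gr\mcF).$$
The group $H_b$ has finitely many orbits on the strata. Let $S_1,\ldots,S_t$ be representatives and let $K_1,\ldots,K_t$ be their stabilizers, which are compact and open. In particular, $\Gamma$ acts freely on the set of strata. Choose $U$ containing all $\overline{S_i}$ and put $\ell(\mcF)=\sum_i\vol(K_i)^{-1}\chi_{S_i}(\gr\mcF)$. Then the last sum equals $\int_{\Gamma\backslash H_b}\ell(h^*\mcF)\,dh$. This gives \eqref{eq:ell} because $\vol(\Gamma\backslash L^\times)=1$.
\end{proof}

We fix $U$ and $\ell$ from now on. For a bounded complex with torsion homology, put $\ell(\mcK)=\sum_i(-1)^i\ell(H_i(\mcK))$. Then \eqref{eq:ell} also holds for complexes. We will not need any additivity of $\ell$.

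\begin{lem}\label{lem:modp}
Let $\mcK$ be a complex on $U$ whose homology is killed by $p^k$. Then $H_i(\mcK)$ only depends on $\mcK\otimes^{\mathbb L}\mcO_U/p^{2k}$.
\end{lem}

\begin{proof}
For $a\geq k$, there is an exact sequence $0\to H_i(\mcK)\to H_i(\mcK\otimes^{\mathbb L}\mcO_U/p^a)\to H_{i-1}(\mcK)\to0$. The reduction map from $a=2k$ to $a=k$ is the identity on the left term and is $p^k=0$ on the right term. So its image is $H_i(\mcK)$.
\end{proof}

\section{Linearization}\label{s:linear}

\subsection{Change of Lattice}

\begin{lem}\label{lem:K}
Let $\mcN$ be a lattice, let $k\geq0$, and let $z\neq0$.

\noindent(1) The ideal $\mcJ(\mcN,z)$ kills the homology of $\mcK(\mcN,z)$, and it locally contains a power of $p$.

\noindent(2) If $z$ is close to $0$, then $s_z\in p^k\mcN(U)$.

\noindent(3) If $z'$ is close to $z$, then $\mcJ(\mcN,z')=\mcJ(\mcN,z)$ and $\mcK_i(\mcN,z')=\mcK_i(\mcN,z)$ on $U$, and the two differentials agree modulo $p^k$.

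\noindent(4) If $z$ lies outside a certain compact set, then $\mcJ(\mcN,z)|_U=\mcO_U$.
\end{lem}

\begin{proof}
Every homology class is locally represented by some $\omega\in\bigwedge^i\mcN^\vee$ with $d_z\omega=0$. If $a=d_z\xi$ with $\xi\in\mcN^\vee$, then $a\omega=d_z(\xi\wedge\omega)$. Since $s_z$ has no zeros on the generic fiber, $d_z(\mcN^\vee)$ locally contains a power of $p$. This proves (1).

Part (2) holds because $s_z$ is linear in $z$. Part (3) follows from (2) applied to $z'-z$, together with (1) and Nakayama's lemma. Choose a compact subset of $D_{b,-}\setminus\{0\}$ whose multiples by $p^{\mbZ}$ cover $D_{b,-}\setminus\{0\}$. By (1) and (3), one power of $p$ lies in $\mcJ(\mcN,z)|_U$ for all $z$ in this subset. Scaling gives (4).
\end{proof}

The orbit of a regular semi-simple $z$ is closed. So (4) implies that $V(\mcJ(\mcN,z))$ is quasi-compact modulo $\Gamma$, and $I(\mcN,z)$ is defined.

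\begin{proof}[Proof of Proposition \ref{prop:indep}]
The $H_b$-translates of $U$ cover $\mcM$, so any lattice contains a $p$-power multiple of any other. We may hence assume that $\mcN'\subseteq\mcN$. Then $\mcK(\mcN,z)\subseteq\mcK(\mcN',z)$. Let $\mcC=\mcC(z)$ be the quotient complex. It is killed by a power $p^k$ that does not depend on $z$.

Put $\mcJ=\mcJ(\mcN,z)$. This ideal is contained in $\mcJ(\mcN',z)$, so $\mcC$ is exact away from $V(\mcJ)$. Hence the terms of $\mcC/\mcJ\mcC$ and the homology of $\mcJ\mcC$ are supported on $V(\mcJ)$. The long exact homology sequences give
$$I(\mcN',z)-I(\mcN,z)=\chi_\Gamma(\mcC)=\chi_\Gamma(\mcJ\mcC)+\sum_i(-1)^i\chi_\Gamma(\mcC_i/\mcJ\mcC_i).$$
By \eqref{eq:ell}, this is the orbital integral of the function
$$\phi(z)=\ell(\mcJ\mcC)+\sum_i(-1)^i\ell(\mcC_i/\mcJ\mcC_i),\qquad z\neq0.$$
By Lemma \ref{lem:K} (3), the restrictions of $\mcJ$ and $\mcC$ to $U$ are locally constant in $z\neq0$. So $\phi$ is locally constant, and by (4) it has bounded support. If $z$ is close to $0$, then (2) shows that on $U$ we have $\mcJ\subseteq(p^k)$ and $\mcC_i=\bigwedge^i\mcN'^\vee/\bigwedge^i\mcN^\vee$. Then $\mcJ\mcC|_U=0$, and $\phi(z)$ does not depend on $z$. So $\phi$ extends to an element of $C_c^\infty(D_{b,-})$.
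\end{proof}

\subsection{The Intersection near the Identity}

\begin{lem}\label{lem:near}
If $z\neq0$ is close to $0$, then for all $i$,
$$\gr H_i(\mcT(1+z))|_U\cong\gr H_i(\mcK(\mcN_D,z))|_U.$$
\end{lem}

\begin{proof}
Put $g=1+z$. Cover $U$ by finitely many affine opens $\Spf R=\mcM\cap\Spf A$, where $\Spf A\subset\mcM_D$ is open and where $x:A\to R$ is the quotient by a regular sequence $f=(f_1,\ldots,f_n)$. By Lemma \ref{lem:basic} (1), the morphism $g^{-1}$ is given on $\Spf R$ by a homomorphism $x_g:A\to R$, and $x_g\to x$ in the $p$-adic topology as $z\to0$. The complex $\mcT(g)$ is the Koszul complex of $x_g(f)\in R^n$. The complex $\mcK(\mcN_D,z)$ is the Koszul complex of the coordinate vector $s\in R^n$ of $s_z$ in the basis dual to $f$.

\emph{Claim: For $z$ close to $0$, we have $s=c\cdot x_g(f)$ with $c\in1+pM_n(R)$.}
Extend $x$ and $x_g$ linearly to $A\otimes_{O_{\breve F}}O_{\breve E}$, and let $\mathfrak a$ be the kernel of $x$ on this ring. Let $\Sp T$ be the tube $\{|\mathfrak a|\leq|p|^k\}$ in its generic fiber. It is affinoid because $R$ is $p$-adic. Fix $0\neq w_0\in W\subset V_+$ and a basis $w_1,\ldots,w_n$ of $V_-$. Choose $k$ so large that $\varphi(w_0)$ has no zero on $\Sp T$ and that $T/(f)=R[1/p]$. (If $e=2$, the latter means that the tube misses the conjugate of $\Sp R[1/p]$.) For $z$ close to $0$, the map $x_g$ extends to $T$, and $x_g(t)\to x(t)$ for every $t\in T$.

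The functions $h_i=\varphi(w_i)/\varphi(w_0)\in T$ are local equations for $\mbP(V_+)$, so they vanish on $\Sp R[1/p]$. Thus $h=a\cdot f$ for some $a\in M_n(T)$. The matrix $x(a)$ is invertible because the period morphism is \'etale. Since $g^{-1}$ sends the period $\varphi$ to $\varphi\circ(1+z)$, we have the exact identity
$$x_g(h_i)=\varphi(zw_i)/\varphi(w_0).$$
These are the coordinates of $s_z$ in the basis dual to $h$. Therefore
$$s=x(a)^{-1}x_g(h)=x(a)^{-1}x_g(a)\cdot x_g(f).$$
The matrix $x(a)^{-1}x_g(a)$ tends to $1$, which proves the claim.

The claim provides isomorphisms of the two complexes on each $\Spf R$. We compare them on finitely many affines that cover the overlaps. Two choices of equations are related by $f'=b\cdot f$ with $b\in GL_n(A)$. The canonical identification of the Tor-sheaves is induced by $x_g(b)$, while the transition map of $\mcN_D$ is induced by $x(b)$. These matrices agree modulo $p$. So two of our local isomorphisms differ by an automorphism of the Koszul complex of $s$ that is congruent to $1$ modulo $p$. The terms of this complex are $p$-torsion free, so the automorphism has the form $1+p\vartheta$ with $\vartheta$ a map of complexes. It hence acts trivially on $\gr H_i$, and the induced isomorphisms on $\gr H_i$ glue.
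\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Define $\Phi(g)=\ell(\mcT(g))$ on $(G_b\setminus N_b)/H_b$. By Lemma \ref{lem:basic} (2), it vanishes outside a compact subset of $G_b/H_b$. By parts (1) and (3) of that lemma and Nakayama's lemma, the ideal of $U\cap g\mcM$ is locally constant in $g$ and contains a power of $p$. This ideal kills the homology of $\mcT(g)|_U$. So Lemma \ref{lem:basic} (1) and Lemma \ref{lem:modp} show that $\Phi$ is locally constant.

Define $\Psi((1+z)H_b)=\ell(\mcK(\mcN_D,z))$ for $0\neq z\in\mathfrak n$, and extend it by zero to $(G_b\setminus H_b)/H_b$. By Lemmas \ref{lem:K} and \ref{lem:modp}, $\Psi$ is locally constant and vanishes outside a compact subset of $\mathfrak n$. Lemma \ref{lem:near} shows that $\Phi=\Psi$ near the base point. If $e=2$, then moreover $\Phi(gj)=\Phi(g)$ by Proposition \ref{prop:cycle}. Thus
$$g\longmapsto\Phi(g)-\Psi(g)-(e-1)\Psi(gj)$$
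vanishes near $N_b/H_b$ and defines an element $\bar f\in C_c^\infty(G_b/H_b)$. Integrating over the orbit of $gH_b$ and using \eqref{eq:ell} and \eqref{eq:orbA} proves the proposition.
\end{proof}

\section{The Standard Lattice}\label{s:standard}

It remains to prove Proposition \ref{prop:standard}. In this section, analytic spaces are Berkovich spaces and all norms are ultrametric.

\subsection{Definition}

Every point $\varphi\in\bOm^\an$ defines a norm $|\varphi|$ on $W$, up to scaling. We give $\sfN$ the metric
\begin{equation}\label{eq:metric}
\|\psi\|=\max_{0\neq w\in W}|\psi(w)|/|\varphi(w)|.
\end{equation}
The formal scheme $\bOm$ is covered by charts that are indexed by the complete lattice chains $(\Lambda_i)$ in $W$, see \cite[\S12.1]{LM}. Over such a chart, $\varphi$ maps each $\Lambda_i$ to a line bundle, and every element of $\Lambda_i\setminus\Lambda_{i+1}$ maps to a generator. This has two consequences. First, a basis $e_1,\ldots,e_n$ that is adapted to the chain is orthogonal for all norms $|\varphi|$ over the chart. So the sections of $\sfN$ of norm $\leq1$ form a lattice $\mcN_0$, with coordinates $\psi(e_i)/\varphi(e_i)$. Second, for non-zero $w,w'\in W$, either $\varphi(w')/\varphi(w)$ or its inverse is regular on the chart.

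Fix a regular semi-simple $z$, with $y=y(z)$, and put $s=s_z$. The coordinates of $s$ are $\varphi(ye_i)/\varphi(e_i)$. So on every chart, either $s$ is a section of $\mcN_0$, or $\mcJ(\mcN_0,z)$ is the unit ideal and $\|s\|\geq1$. Hence $\mcK(\mcN_0,z)$ is the Koszul complex of $s$ near the zero scheme $Z$ of $s$, and it is exact elsewhere.

Let $\Gamma_0\subset\Gamma$ be the kernel of $v_E\circ\det$. It is trivial if $L$ is a field, and then $\Gamma$ has $\nu(\delta)$ orbits on the connected components of $\mcM$. All components contribute equally to $I(\mcN_0,z)$, and $v_E(\det y^2)=e(r-nv(u))$. We replace $\Gamma_0$ by a subgroup of finite index that acts discontinuously. Then we have to show that
\begin{equation}\label{eq:goal}
\chi\big(\Gamma_0\backslash\bOm,\ \mcK(\mcN_0,z)\big)=\begin{cases}\max\{\tfrac12v_E(\det y^2),0\}&\text{if $L$ is a field,}\\0&\text{otherwise.}\end{cases}
\end{equation}

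\subsection{Chern Measures}

Let $K/\breve E$ be a finite extension and let $X$ be a smooth analytic space over $K$ of dimension $n-1$. We consider normal flat formal models of $X$, and assume that the components of their special fibers are proper. A \emph{model metric} on a vector bundle on $X$ is one that comes from a vector bundle on some model. We freely use that open subspaces, coherent lattices and their gluing can be realized on models after admissible blow ups, and that coherent lattices can be made locally free in this way \cite{BL}.

Let $\sfN$ be a bundle of rank $n$ on $X$ with a model metric, and let $s$ be a section without zeros. Blow up the fractional ideal generated by the coordinates of $s$. On the resulting model, $s$ defines a line subbundle $\mcO(\mcE)$, where $\mcE$ is a Cartier divisor supported on the special fiber. Let $\mcQ$ be the quotient bundle, which has rank $n-1$. Each component $P$ of the special fiber has a multiplicity $m_P$ and determines a point $\xi_P\in X$. We define a discrete measure on $X$ by
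$$\mu(\xi_P)=m_P\deg c_{n-1}(\mcQ|_P).$$
By the projection formula, it does not depend on the model. For a real number $t>0$, we write $v_E(t)$ for the valuation that corresponds to the absolute value $t$.

\begin{lem}\label{lem:measure}
(1) The restriction of $\mu$ to an open subset $O\subseteq X$ only depends on $O$ and on the restrictions of $\sfN$, its metric and $s$.

\noindent(2) If $X$ is proper, then $\mu(X)=\sum_i(-1)^i\chi(X,\bigwedge^i(\sfN/s)^\vee)$.

\noindent(3) For $X=\Gamma_0\backslash\bOm^\an_K$ and the metric \eqref{eq:metric}, the left hand side of \eqref{eq:goal} equals
$$\sum_\xi\max\{v_E(\|s(\xi)\|),0\}\,\mu(\xi).$$
\end{lem}

\begin{proof}
(1) Let $X_1\subset O$ be a compact analytic domain that is a neighborhood of $\xi_P$. Cover the rest of $X$ by analytic domains that do not contain $\xi_P$. On a suitable model, all these domains come from open formal subschemes. Only the one for $X_1$ contains the generic point of $P$, so it contains all of $P$. Hence $\mu(\xi_P)$ can be computed on a model of $X_1$.

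(2) The Chern character of $\sum_i(-1)^i[\bigwedge^i\mcQ^\vee]$ begins with $c_{n-1}(\mcQ)$. So by Riemann--Roch \cite[Theorem 18.3]{Fu}, $\mu(X)$ is the Euler characteristic of this class on the special fiber. The model is proper and flat, so this equals the Euler characteristic on the generic fiber.

(3) Extend scalars to $O_K$ and filter the Koszul complex by the powers of the ideal of $Z$. The associated graded complex is the derived restriction of the normal cone of $Z$ to the zero section of $\mcN_0|_Z$. It has the same Euler characteristic. The cone has pure dimension $n$, so by Riemann--Roch this number is the degree of the intersection of the cone with the zero section. By \cite[Proposition 6.1 and Corollary 4.2.2]{Fu}, it equals
$$\deg\big(c(\mcN_0)(1+\mcE)^{-1}\cap[\mcE^+]\big)=\deg\big(c_{n-1}(\mcQ)\cap[\mcE^+]\big).$$
Here $\mcE^+$ is the inverse image of $Z$, which is the positive part of $\mcE$. The multiplicity of $P$ in $\mcE$ is $[K:\breve E]\,m_P\,v_E(\|s(\xi_P)\|)$. Finally, the extension of scalars multiplied all lengths by $[K:\breve E]$.
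\end{proof}

We return to $\sfN=\Hom_\sigma(W,\mcL)$ and $s=\varphi\circ y$. Both are defined on all of $\mbP(V_+)$, and $s$ has no zeros there because $y$ is invertible. The following vanishing statement is the key point of the computation.

\begin{lem}\label{lem:vanishing}
Consider a model metric of the form $\|\psi\|=\max_w|\psi(w)|/N_\varphi(w)$, for a family of norms $N_\varphi$ on $W$. Assume that $0\neq w\in W$ satisfies $N_\varphi(w)=|\varphi(w)|$ near a point $\xi$, and that
$$|\varphi(yw)|<\|s\|\cdot|\varphi(w)|\quad\text{at }\xi.$$
Then $\mu(\xi)=0$.
\end{lem}

\begin{proof}
Let $\xi=\xi_P$. The linear form $\psi\mapsto\psi(w)/\varphi(w)$ has norm exactly $1$ near $\xi$. So on a suitable model, it maps the vector bundle onto the structure sheaf in a neighborhood of $P$, as in the proof of Lemma \ref{lem:measure} (1). The inequality says that its restriction to $\mcO(\mcE)$ vanishes along $P$. Hence $\mcQ|_P$ has the quotient $\mcO_P$, and its top Chern class vanishes.
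\end{proof}

Let $\mu$ now be the measure for \eqref{eq:metric}. If $\mu(\xi)\neq0$, then Lemma \ref{lem:vanishing} shows that $|\varphi(yw)|=\|s\|\cdot|\varphi(w)|$ at $\xi$ for \emph{all} $w$. So every eigenvalue of $y^2$ has absolute value $\|s(\xi)\|^2$. If the eigenvalues of $y^2$ do not all have the same absolute value, then $L$ is not a field and $\mu=0$, so \eqref{eq:goal} holds.

Assume from now on that all eigenvalues have absolute value $\varrho^2$. Then $\|s\|=\varrho$ on the support of $\mu$, and $v_E(\varrho)=v_E(\det y^2)/2n$. By Lemma \ref{lem:measure} (3), the proof of Proposition \ref{prop:standard} is reduced to the following statement.

\begin{prop}\label{prop:mass}
The measure $\mu$ on $\Gamma_0\backslash\bOm^\an_K$ has finite support. Its total mass is $n$ if $L$ is a field, and $0$ otherwise.
\end{prop}

We are free to choose $K$, and we prove this for $K$ sufficiently large.

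\subsection{Compactification}

Write $L=\prod_iL_i$ as a product of fields, and decompose $W=\bigoplus_iW_i$ and $w=(w_i)$ accordingly. Each $W_i$ is free of rank one over $E\otimes_FL_i$. Start from the spectral norm on this algebra and replace it by $\max\{\|w\|,\varrho^{-1}\|yw\|\}$. We obtain an $E$-norm on $W_i$ with
$$\|aw\|=|a|\,\|w\|\quad(a\in L_i),\qquad\|yw\|=\varrho\|w\|.$$
For a seminorm $N$ on $W$, put $c_i(N)=\max_{0\neq w\in W_i}N(w)/\|w\|$.

\begin{lem}\label{lem:norms}
There is $0<c\leq1$ with the following property. If $N$ is an $E$-norm on $W$ such that $N(yw)\leq\varrho N(w)$ for all $w$, then $N(w)\geq c\cdot\max_ic_i(N)\|w_i\|$ for all $w$.
\end{lem}

\begin{proof}
The algebra $\bigoplus_{k<2n}Ey^k$ is a quaternion algebra over $L$, so it equals $\End_L(W)$. Hence the operator norm for $N$ on $\End_L(W)$ is bounded by a norm that does not depend on $N$. Let $w_i\neq0$ and choose $0\neq w'\in W_i$ with $N(w')=c_i(N)\|w'\|$. There is $a\in\End_L(W)$ with $aw=w'$ whose size is at most a constant times $\|w'\|/\|w_i\|$. Thus $c_i(N)\|w'\|=N(aw)$ is at most a constant times $N(w)\|w'\|/\|w_i\|$.
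\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mass}]
Choose $K$ such that all non-zero values $\|w_i\|$ lie in $|K^\times|$, and choose $\kappa\in|K^\times|$ with $\kappa<c$. Let $X\subseteq\mbP(V_+)^\an_K$ be the open set of all $\varphi$ that are non-zero on every $W_i$. The map $\varphi\mapsto(\log c_i(|\varphi|))_i$, taken modulo the diagonal, is proper on $X$. The group $\Gamma_0$ acts on its target by a full lattice of translations. So $\Gamma_0\backslash X$ is a smooth and proper analytic space. For $\varphi\in X$, define two norms on $W$ by
$$\|w\|_\varphi=\max_i\,c_i(|\varphi|)\,\|w_i\|,\qquad N_\varphi(w)=\max\{|\varphi(w)|,\ \kappa\|w\|_\varphi\}.$$
Both families are $\Gamma_0$-equivariant. They satisfy
\begin{equation}\label{eq:norms}
|\varphi(w)|\leq\|w\|_\varphi,\qquad\|yw\|_\varphi=\varrho\|w\|_\varphi,\qquad c_i(N_\varphi)=c_i(|\varphi|).
\end{equation}

We claim that $\|\psi\|'=\max_w|\psi(w)|/N_\varphi(w)$ is a model metric on $\Gamma_0\backslash X$. Over a compact subset of $X$, the norms $N_\varphi$ stay in a bounded part of the building of $PGL(W)$. This part is covered by finitely many apartments, so the maximum may be taken over a finite set of vectors $w$. For each $w$, the function $N_\varphi(w)$ is the maximum of the absolute values of finitely many linear forms without a common zero on $X$. So the metric is defined by a coherent lattice after a blow up, which proves the claim. Let $\mu'$ be the associated measure.

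Consider the open set
$$O=\{\varphi\in X\ :\ |\varphi(w)|>\kappa\|w\|_\varphi\text{ for all }w\neq0\}.$$
It is contained in $\bOm^\an_K$, and the two metrics agree on it. We show that both measures are supported on $\Gamma_0\backslash O$. For $\mu$, this follows from Lemma \ref{lem:norms} applied to $N=|\varphi|$.

Let $\varphi$ be a point with $\mu'(\varphi)\neq0$. Choose $0\neq w_0\in W$ with $|\varphi(w_0)|=\|w_0\|_\varphi$. Since $\kappa<1$, the identity $N_\varphi(w_0)=|\varphi(w_0)|$ holds in a neighborhood of $\varphi$. By \eqref{eq:norms}, we have $|\varphi(yw_0)|\leq\varrho|\varphi(w_0)|$. So Lemma \ref{lem:vanishing} forces $\|s\|'\leq\varrho$. This means that $|\varphi(yw)|\leq\varrho N_\varphi(w)$ for all $w$. By \eqref{eq:norms} again, $N_\varphi(yw)\leq\varrho N_\varphi(w)$. Lemma \ref{lem:norms} now gives $N_\varphi(w)\geq c\|w\|_\varphi>\kappa\|w\|_\varphi$ for all $w\neq0$. Hence $\varphi\in O$.

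By Lemma \ref{lem:measure} (1), we conclude that $\mu=\mu'$. In particular, its support is finite, and its total mass is given by Lemma \ref{lem:measure} (2). If $L$ is a field, then $\Gamma_0\backslash X=\mbP^{n-1}$. Composition with $y^{-1}$ and the Euler sequence identify $\sfN/s$ with the tangent bundle. So the total mass is $\sum_i(-1)^i\chi(\mbP^{n-1},\Omega^i)=n$.

If $L$ is not a field, let $\mathrm{pr}\in L$ be the projection to one of the summands $W_i$. The section $\varphi\circ y\circ\mathrm{pr}$ is $\Gamma_0$-invariant, and it is linearly independent of $s$ at every point of $X$. So $\sfN/s$ has a section without zeros. Its Koszul complex is exact, and the total mass is $0$.
\end{proof}

This proves Proposition \ref{prop:standard}, and with it Theorems \ref{thm:B} and \ref{thm:A}.

\end{document}
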